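\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\md}{md}
\DeclareMathOperator{\aff}{aff}
\DeclareMathOperator{\Stop}{Stop}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\e}{\epsilon}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\title[Flatness, area, and the traveling salesman theorem]{Flatness, area, and the traveling salesman theorem on metric manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

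\begin{abstract}
We prove a traveling salesman theorem for linearly locally contractible (LLC) metric manifolds of any dimension. The Hausdorff measure of such a manifold is bounded above and below by sums, over locations and scales, of powers of its Gromov--Hausdorff distance to normed spaces. No embedding, doubling condition, or Ahlfors regularity is assumed. As an application, we extend the Bishop--Jones theorem on wiggly sets to these spaces: an LLC $n$-manifold that is $\e$-far from flat in every small ball has dimension at least $n+c\e^{2n+3}$. We also obtain a traveling salesman estimate for LLC manifolds in uniformly convex Banach spaces.
\end{abstract}

\maketitle

\section{Introduction}

A curve of finite length cannot be far from a line at too many locations and scales. The Analyst's Traveling Salesman Theorem of Jones \cite{Jones} and Okikiolu \cite{Ok} makes this precise by comparing length with a multiscale sum of flatness numbers. The theorem has been extended in two directions:
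\begin{itemize}
\item To curves in more general spaces. See \cite{Sch} for Hilbert space, \cite{BM} for Banach spaces, and \cite{Hah,DSch} for metric spaces.
\item To sets of higher dimension, by David and Semmes \cite{DS} in the Ahlfors regular case, and by Azzam and Schul \cite{AS18}, Villa \cite{Vil}, and Hyde \cite{Hyde} beyond it. These results concern subsets of Euclidean or Hilbert space.
\end{itemize}
This paper is about doing both at once. In a metric space there are no planes to compare with, so we measure flatness against normed spaces, as in \cite{BHS}.

\begin{definition}
Let $X$ be a compact metric space and $n\geq1$. For $x\in X$ and $r>0$, write
$$\theta_X(x,r)=\frac1r\inf_{\|\cdot\|}d_{GH}\big(B(x,r),B_{\|\cdot\|}(0,r)\big),$$
where the infimum is over all norms on $\R^n$ and $d_{GH}$ is the Gromov--Hausdorff distance. Fix $A\geq100$. For $k\geq0$ let $r_k=2^{-k}\diam X$ and let $N_k$ be a maximal $(r_k/A)$-separated subset of $X$. For $p>0$, set
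$$J_p(X)=\sum_{k\geq0}\sum_{x\in N_k}\theta_X(x,r_k)^p\,r_k^n.$$
\end{definition}

\begin{question}\label{q:main}
Let $n\geq2$. Does the measure $\HH^n(X)$ of a metric $n$-manifold control $J_p(X)$ for some $p$, in the way that the length of a curve controls the sum of Jones?
\end{question}

Two examples show that a quantitative topological hypothesis is needed. A self-similar Ahlfors $n$-regular Cantor set has finite measure, but every scale contributes a fixed amount to $J_p$. The manifold $\mathbb S^1\times\e\mathbb S^{n-1}$ has measure tending to $0$ with $\e$, while $J_p$ stays bounded below. The standard hypothesis that excludes the second example is the following.

\begin{definition}
A compact metric space $X$ is \emph{$L$-linearly locally contractible} (\emph{$L$-LLC}) if each ball $B(x,r)$ with $r\leq L^{-1}\diam X$ is contractible in $B(x,Lr)$. An \emph{$L$-LLC $n$-manifold} is such a space that is homeomorphic to a closed connected $n$-manifold.
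\end{definition}

For these spaces there are two partial answers to Question \ref{q:main}. Basso, Marti, and Wenger \cite{BMW} proved that oriented LLC manifolds of finite measure are rectifiable, which is a qualitative statement. If $X$ is also Ahlfors $n$-regular, then it is uniformly rectifiable by a theorem of G.~C.~David \cite{GCD}. The work of Bate, Hyde, and Schul \cite{BHS} then gives a Carleson condition for the balls with $\theta_X>\e$, for each fixed $\e$. To our knowledge, no bound on $J_p$ was known for any $p$, even in the Ahlfors regular case. Our main theorem answers Question \ref{q:main} for all LLC manifolds.

\begin{theorem}\label{thm:main}
Given $n$, $L$, $A$, and $p>2n+2$, there is a constant $C$ such that every $L$-LLC $n$-manifold $X$ satisfies
\begin{equation}\label{eq:main}
C^{-1}J_p(X)\leq\HH^n(X)\leq C\,J_{1/2}(X).
\end{equation}
\end{theorem}

The first inequality is the substantial one. It follows from the local result Theorem \ref{thm:local} below. The second holds in every compact metric space. We do not assume that $X$ is doubling or orientable.

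We do not claim that the exponents in \eqref{eq:main} are optimal. For doubling curves, a sharp necessary condition is given in \cite{DSch}. In higher dimensions we leave the following open.

\begin{question}
For $n\geq2$, does the first inequality in \eqref{eq:main} hold for all $p>n$?
\end{question}

We now describe two applications.

\subsection{Wiggly manifolds}
Bishop and Jones \cite{BJ} proved that a planar continuum that is uniformly far from lines has Hausdorff dimension larger than $1$. Azzam \cite{Azz} extended this to continua in metric spaces. G.~David \cite{D04} and Villa \cite{Vil} extended it to higher-dimensional subsets of Euclidean space that satisfy a topological condition. We obtain a version that is both metric and higher-dimensional.

\begin{theorem}\label{thm:wiggly}
Let $X$ be an $L$-LLC $n$-manifold and let $p>2n+2$. Suppose that $\theta_X(x,r)\geq\e>0$ for all $x\in X$ and all $r$ below some $r_0>0$. Then
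$$\dim_H X\geq n+c\,\e^p,\qquad c=c(n,L,p)>0.$$
\end{theorem}

\subsection{Uniformly convex spaces}
If $X$ lies in a Banach space $Y$, one can also use the usual bilateral numbers
$$\theta_X^Y(x,r)=\frac1r\inf_V\max\Big\{\sup_{y\in X\cap B(x,r)}\dist(y,V),\ \sup_{z\in V\cap B(x,r)}\dist(z,X)\Big\},$$
where $V$ runs over the affine $n$-planes of $Y$. Let $J_p^Y(X)$ be the corresponding sum. Here we get a better exponent.

\begin{theorem}\label{thm:banach}
Let $Y$ be a Banach space whose modulus of convexity has power type $q\geq2$, and let $X\subset Y$ be an $L$-LLC $n$-manifold. If $p\geq q$ and $p>n$, then
$$J_p^Y(X)\leq C\,\HH^n(X),$$
where $C$ depends only on $n$, $L$, $A$, $p$, and the modulus of convexity.
\end{theorem}

For $n=1$, the exponent $p=q$ is the one found by Badger and McCurdy \cite{BM} for curves.

\subsection{Outline of the paper}
Our starting point is the theorem of David and Vellis \cite{DV} that unilateral flatness implies bilateral flatness on LLC manifolds in Euclidean space. They use a compactness argument and then degree theory to show that the projection to an approximating plane leaves no holes. In Section \ref{sec:LLC}, after the preliminaries of Section \ref{sec:prelim}, we apply this idea to a Lipschitz map $f\colon X\to\R^n$ in place of the projection. If the image of each piece of $X$ has no holes, then two pieces whose images touch must overlap in a set of definite measure. A counting argument shows that such overlaps are rare, so $f$ is a chart at most scales. In Section \ref{sec:corona} this gives a corona decomposition of $X$ whose cost is at most a multiple of $\HH^n(X)$.

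The link between the absence of holes and bi-Lipschitz behavior goes back to G.~David \cite{D88}. It was used for Ahlfors regular manifolds in \cite{GCD}, from which we take the use of Theorem \ref{thm:BK} below. The weights in Section \ref{sec:corona} come from the Frostman-type construction of Azzam and Villa \cite{AV}.

Section \ref{sec:diff} treats the differentiation of Lipschitz maps. The first inequality of Theorem \ref{thm:main}, Theorem \ref{thm:wiggly}, and Theorem \ref{thm:banach} are proven in Section \ref{sec:proofs}. The second inequality is proven in Section \ref{sec:converse}.

\section{Notation and preliminaries}\label{sec:prelim}

Balls are closed unless stated otherwise. We write $|E|$ for Lebesgue measure and $\dim$ for topological dimension. For $0<\delta\leq\infty$, the quantity $\HH^n_\delta(E)$ is the infimum of $\sum_i(\diam E_i)^n$ over countable covers of $E$ by sets of diameter at most $\delta$. Constants in $\lesssim$ and $\simeq$ depend only on $n$ and $L$, and on $p$, $A$, and the modulus of convexity where these occur. Further dependence is shown by a subscript.

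Until Section \ref{sec:converse}, $X$ is an $L$-LLC $n$-manifold with $\diam X=1$.

By \cite[Theorem 2.1]{KRS}, which applies to every compact metric space, there are nested finite Borel partitions $\DD_k$ of $X$, $k\geq0$, such that each $Q\in\DD_k$ has a center $x_Q$ with
$$B(x_Q,\ell(Q)/3)\subset Q\subset B(x_Q,2\ell(Q)),\qquad\diam Q\leq3\ell(Q),\qquad\ell(Q):=10^{-k}.$$
We may take $\DD_0=\{X\}$. The elements of $\DD_k$ are the \emph{cubes} of \emph{generation} $k$. Cubes of different generations are regarded as distinct, and $P\subset Q$ for cubes means that $P$ is $Q$ or a descendant of $Q$. A \emph{tree} is a finite family $S$ of cubes with a largest element, its \emph{top}, that contains every cube between any of its elements and the top. We write $\ell(S)$ for the size of the top.

The next lemma is standard. It is proven by passing to the nerve of a fine cover and extending over one skeleton at a time; see \cite{Pet} and \cite[Section 5]{Sem}.

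\begin{lemma}\label{lem:ext}
For each $m$ there is $C=C(m,L)$ such that the following hold whenever $Z$ is a compact metric space with $\dim Z\leq m$ and $0<t\leq1/C$.
\begin{enumerate}[(a)]
\item Let $u\colon Z\to X$ be any map. If each point of $Z$ has a neighborhood whose image has diameter at most $t$, then $u$ is within $Ct$ of a continuous map.
\item Two continuous maps $Z\to X$ within $t$ of each other are joined by a homotopy whose tracks have diameter at most $Ct$.
\end{enumerate}
\end{lemma}

We use three more known results. In each of them, $Z$ is a compact metric space.

\begin{theorem}[\cite{LLNR}]\label{thm:LLNR}
There is $C(n)$ such that, if $t>C(n)\HH^n_\infty(Z)^{1/n}$, then $Z$ has a finite open cover of multiplicity at most $n$ by sets of diameter at most $t$.
\end{theorem}

\begin{theorem}[{\cite[Theorem VI.2]{HW}}]\label{thm:stable}
If $\dim Z\geq n$, then there are a continuous map $F\colon Z\to\R^n$ and $\e>0$ such that the image of every continuous map within $\e$ of $F$ contains $B(0,\e)$.
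\end{theorem}

By approximation, $F$ may be taken to be Lipschitz.

\begin{theorem}[{\cite[Theorem 3.4]{BK}}]\label{thm:BK}
Suppose that every nonempty open subset of $Z$ has dimension at least $n$. Let $f\colon Z\to\R^n$ be continuous, with fibers of bounded cardinality. Then there is an open subset $V$ of $\R^n$, dense in $f(Z)$, such that $f^{-1}(V)$ is dense in $Z$ and $f\colon f^{-1}(V)\to V$ is a covering map.
\end{theorem}

\section{LLC manifolds}\label{sec:LLC}

The main result of this section is Proposition \ref{prop:chart}. To prepare for its compactness argument, we first show that $X$ is doubling at most locations and scales. Homology and degrees are taken with $\Z_2$ coefficients.

\begin{lemma}\label{lem:width}
There is $c=c(n,L)>0$ such that no ball $B=B(x,r)$ with $r\leq1$ has a finite open cover of multiplicity at most $n$ by sets of diameter at most $cr$. Consequently $\HH^n_\infty(B)\gtrsim r^n$.
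\end{lemma}

\begin{proof}
Suppose that $\{U_i\}$ is such a cover. Its nerve $\Sigma$ has dimension at most $n-1$, and a partition of unity gives a map $\psi\colon B\to\Sigma$. Send each point of $\Sigma$ to a point of $U_i$, where $i$ is a vertex of the smallest simplex containing it. Lemma \ref{lem:ext}(a) turns this into a continuous map $\phi\colon\Sigma\to X$ such that $\phi\circ\psi$ moves points by $\lesssim cr$. If $c$ is small, Lemma \ref{lem:ext}(b) shows that $\phi\circ\psi$ is homotopic to the inclusion as a map of pairs
$$(B,B\setminus B(x,r/2))\to(X,X\setminus\{x\}).$$
The inclusion is nonzero on $H_n$, by excision. But $\phi\circ\psi$ factors through the group $H_n(\Sigma,\Sigma\setminus\phi^{-1}(x))=0$, a contradiction. The last claim follows from Theorem \ref{thm:LLNR}.
\end{proof}

A set of diameter at most $\ell(Q)/10$ that meets $B(x_Q,\ell(Q)/5)$ lies in $Q$. So there is $c_1>0$ such that every cover $\mathcal U$ of a cube $Q$ by such sets satisfies
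\begin{equation}\label{eq:inside}
\sum_{U\in\mathcal U,\ U\subset Q}(\diam U)^n\geq c_1\ell(Q)^n.
\end{equation}
In particular, for every $E\subset X$,
\begin{equation}\label{eq:level}
\sum_{Q\in\DD_k,\ Q\subset E}\ell(Q)^n\lesssim\HH^n_\delta(E)\qquad\text{if }\delta\leq10^{-k-1}.
\end{equation}

\subsection{Crowded and tame cubes}
Given $\lambda\geq1$, call a cube $Q$ \emph{$\lambda$-crowded} if $B(x_Q,\lambda\ell(Q))$ contains more than $2(10\lambda)^n/c_1$ centers of cubes of its generation.

\begin{lemma}\label{lem:crowded}
Let $x\in X$ and $r,\delta>0$. The $\lambda$-crowded cubes with $x_Q\in B(x,r)$ and $10\delta\leq\ell(Q)\leq r$ satisfy
$$\sum\ell(Q)^n\lesssim_\lambda\HH^n_\delta(B(x,10\lambda r)).$$
\end{lemma}

\begin{proof}
The function $h(t)=\HH^n_t(B(x,10\lambda r))$ is finite and nonincreasing. Let $\mathcal C$ consist of those cubes in the statement that have a given size $\ell$. Choose a maximal $3\lambda\ell$-separated subset $\{z_i\}$ of their centers. Assign each cube of size $\ell$ whose center is within $3\lambda\ell$ of $\{z_i\}$ to a nearest $z_i$. Let $m_i$ be the number of cubes assigned to $z_i$, and let $U_i$ be their union. Then
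$$m_i>2(10\lambda)^n/c_1,\qquad\sum_im_i\geq\#\mathcal C,\qquad\diam U_i\leq10\lambda\ell,\qquad U_i\subset B(x,10\lambda r).$$
Take any cover of $B(x,10\lambda r)$ by sets of diameter at most $\ell/10$. Remove the sets contained in some $U_i$, and add the sets $U_i$. By \eqref{eq:inside},
$$h(\ell/10)-h(10\lambda\ell)\geq\sum_i\big(c_1m_i-(10\lambda)^n\big)\ell^n\geq\tfrac12c_1\,\#\mathcal C\,\ell^n.$$
The sum of the left side over all generations with $\ell\geq10\delta$ telescopes, and is $\lesssim_\lambda h(\delta)$.
\end{proof}

\begin{definition}
Let $M\geq2$ be an integer. A cube $P$ is \emph{$M$-near} $Q$ if their generations differ by at most $M$ and $d(x_P,x_Q)\leq10^M\ell(Q)$. The cube $Q$ is \emph{$M$-tame} if its generation is at least $M$ and no cube $M$-near $Q$ is $1000$-crowded or $10^{3M}$-crowded.
\end{definition}

We will often use the following consequence of the definitions.
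\begin{equation}\label{eq:few}
\parbox{0.82\textwidth}{If some cubes of size $\ell$ are not $10^{3M}$-crowded and their centers are within $10^{3M}\ell$ of one another, then there are $\lesssim_M1$ of them.}
\end{equation}

\begin{lemma}\label{lem:tame}
There is $\Lambda=\Lambda(M)\geq10$ such that, for every cube $R$ and every $k$, the cubes $Q\subset R$ of generation at most $k$ that are not $M$-tame satisfy
$$\sum\ell(Q)^n\lesssim_M\HH^n_\delta\big(B(x_R,\Lambda\ell(R))\big),\qquad\delta=10^{-k}/\Lambda.$$
\end{lemma}

\begin{proof}
Generations below $M$ are handled by \eqref{eq:level}, and $10^{3M}$-crowded cubes by Lemma \ref{lem:crowded}. Every remaining $Q$ has a crowded cube $P$ that is $M$-near it. By \eqref{eq:few}, each $P$ arises from $\lesssim_M1$ such cubes $Q$. Now apply Lemma \ref{lem:crowded} to the cubes $P$, with $r=10^{M+1}\ell(R)$.
\end{proof}

\subsection{Limits of tame cubes}\label{subsec:limits}
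Let $Q_j$ be $M_j$-tame cubes in $L$-LLC $n$-manifolds $X_j$, with $M_j\to\infty$. Rescale so that $\ell(Q_j)=1$; then $\diam X_j\to\infty$.

Consider a ball of fixed radius $t$ at bounded distance from $x_{Q_j}$, and choose a size $\ell$ with $10\ell\leq t<100\ell$. For large $j$, the cubes of size $\ell$ that meet the ball are not $1000$-crowded. So the ball is covered by $\lesssim1$ sets of diameter at most $3t/10$. By Gromov's compactness theorem, a subsequence of $(X_j,x_{Q_j})$ converges in the pointed Gromov--Hausdorff sense to a complete doubling space $(Z,z_0)$. In particular, $\dim Z<\infty$.

Thus there are maps $u_j$ into $X_j$, defined on balls that exhaust $Z$, whose distortion tends to $0$ and for which $d(u_j(z_0),x_{Q_j})\to0$. Every sequence $y_j\in X_j$ at bounded distance from $x_{Q_j}$ has a subsequence that converges to some $y\in Z$, in the sense that $d(y_j,u_j(y))\to0$. By Lemma \ref{lem:ext}(a), we may assume that the $u_j$ are continuous.

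Every ball $B(z,r)$ of $Z$ has dimension at least $n$. Indeed, otherwise it has a finite cover by closed sets $F_i$ of arbitrarily small diameter whose $\e$-neighborhoods have multiplicity at most $n$, for some small $\e>0$. For large $j$, the open $\e/3$-neighborhoods of the sets $u_j(F_i)$ then cover $B(u_j(z),r/2)$ with multiplicity at most $n$. This contradicts Lemma \ref{lem:width}.

Our first use of these limits is a local form of a construction of Semmes \cite{Sem}.

\begin{lemma}\label{lem:map}
There are $M_0$ and $c_2>0$, depending only on $n$ and $L$, with the following property. If $M\geq M_0$ and $Q$ is $M$-tame, then there is a $1$-Lipschitz map $f\colon X\to\R^n$ with $|f(Q)|\geq c_2\ell(Q)^n$.
\end{lemma}

\begin{proof}
Otherwise, take counterexamples $Q_j$ for $M_0=j$ and $c_2=1/j$, and pass to a limit as above. Apply Theorem \ref{thm:stable} to $B=B(z_0,1/4)$ to get $\e>0$ and a map $F=(F^1,\dots,F^n)$ that is $\lambda$-Lipschitz for some $\lambda$. Define $F_j\colon X_j\to\R^n$ by
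$$F_j^i(y)=\min_{z\in B}\big(F^i(z)+\lambda\,d(y,u_j(z))\big).$$
These maps are $\lambda\sqrt n$-Lipschitz, and $F_j\circ u_j\to F$ uniformly on $B$. For large $j$ we have $u_j(B)\subset Q_j$, and hence $F_j(Q_j)\supset B(0,\e)$. Dividing $F_j$ by $\lambda\sqrt n$ gives a contradiction.
\end{proof}

\subsection{Maps without holes}

\begin{proposition}\label{prop:chart}
Given $\eta>0$, the following holds for all sufficiently large $M$, depending on $n$, $L$, and $\eta$. Let $Q$ be $M$-tame and let $f\colon X\to\R^n$ be $1$-Lipschitz. Suppose that all cubes $P,P'$ that are $M$-near $Q$ satisfy
\begin{enumerate}[(i)]
\item $|f(P)|\geq\eta\,\ell(P)^n$, and
\item $|f(P)\cap f(P')|\leq\ell(P)^n/M$ whenever $\ell(P)=\ell(P')\leq\dist(P,P')$.
\end{enumerate}
Then $d(y,z)\leq M|f(y)-f(z)|$ whenever $z\in Q$ and $\ell(Q)/100\leq d(y,z)\leq100\ell(Q)$.
\end{proposition}

\begin{proof}
Suppose that there are counterexamples $(X_j,Q_j,f_j)$ with $M_j\to\infty$. Normalize so that $\ell(Q_j)=1$ and $f_j(x_{Q_j})=0$, and pass to a limit as in \S\ref{subsec:limits}. We may assume that $f_j\circ u_j$ converges locally uniformly to a $1$-Lipschitz map $f\colon Z\to\R^n$. The failure of the conclusion gives points $a\neq b$ in $Z$ with $f(a)=f(b)=:w$.

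Suppose that $E_j,E_j'\subset X_j$ stay at bounded distance from $x_{Q_j}$ and that $\dist(E_j,E_j')\geq s>0$. These sets are covered by boundedly many cubes of a fixed size below $s/10$. So (ii) gives
\begin{equation}\label{eq:nooverlap}
|f_j(E_j)\cap f_j(E_j')|\to0.
\end{equation}
We will contradict \eqref{eq:nooverlap} with small balls around $u_j(a)$ and $u_j(b)$.

\emph{Step 1: $f$ has bounded multiplicity.} Let $z_1,\dots,z_m$ be distinct points with the same image $v$. Fix a size $\ell$ much smaller than their mutual distances, and let $P_i$ be the cube of size $\ell$ containing $u_j(z_i)$. For large $j$, all the sets $f_j(P_i)$ lie in $B(v,4\ell)$. By (i) and (ii),
$$m\eta\ell^n-m^2\ell^n/M_j\leq|B(v,4\ell)|.$$
Letting $j\to\infty$ gives $m\lesssim1/\eta$.

\emph{Step 2: $f$ is injective over a dense set.} Let $W$ be the closure of an open ball of $Z$ that contains $a$ and $b$. Every nonempty relatively open subset of $W$ contains a ball of $Z$. So Theorem \ref{thm:BK} applies to $f|_W$ and gives an open set $V\subset\R^n$.

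Each point of $V$ has exactly one preimage in $W$. Otherwise some ball $D\subset V$ has two disjoint lifts $\sigma,\sigma'\colon D\to W$. Both $f_j\circ u_j\circ\sigma$ and $f_j\circ u_j\circ\sigma'$ converge uniformly to the identity of $D$. By Brouwer's theorem, both images contain $\frac12D$ for large $j$. This contradicts \eqref{eq:nooverlap}.

\emph{Step 3: there are no holes near $w$.} Choose $0<s<d(a,b)/10$ so that $B(a,s)\subset W$ and $a$ is the only preimage of $w$ in $B(a,s)$. Let $\Omega_j\subset X_j$ be the open ball of radius $s/2$ around $u_j(a)$. There is $\tau>0$ such that $f_j(\partial\Omega_j)$ misses $B(w,2\tau)$ for large $j$. Since $X_j$ is a manifold, the degree of $f_j|_{\Omega_j}$ is defined and constant on $B(w,\tau)$. We claim that it equals $1$ for large $j$.

Choose $a'\in f^{-1}(V)$ with $d(a,a')<s/4$ and $w':=f(a')\in B(w,\tau)$. Let $D\subset V$ be a ball centered at $w'$, so small that its lift $\sigma$ takes values in $B(a,s/3)$. Put $\phi_j=u_j\circ\sigma\colon D\to\Omega_j$. By Step 2, the compact sets $\Gamma_j=f_j^{-1}(w')\cap\Omega_j$ lie in balls around $u_j(a')$ whose radii tend to $0$. On the other hand, $\phi_j(\partial D)$ stays a definite distance from $u_j(a')$. The LLC condition therefore places $\Gamma_j$ in a single component of $X_j\setminus\phi_j(\partial D)$. So $\phi_j$ has the same degree $e_j$ at all points of $\Gamma_j$. In the sequence
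$$H_n(D,\partial D)\xrightarrow{(\phi_j)_*}H_n(\Omega_j,\Omega_j\setminus\Gamma_j)\xrightarrow{(f_j)_*}H_n(\R^n,\R^n\setminus\{w'\}),$$
the first map thus sends the generator to $e_j$ times the fundamental class. The composition is nonzero, because $f_j\circ\phi_j$ converges to the identity. Hence $(f_j)_*$ is nonzero on the fundamental class, which proves the claim.

It follows that $f_j(\Omega_j)\supset B(w,\tau)$ for large $j$. The same argument applies at $b$, and together these contradict \eqref{eq:nooverlap}.
\end{proof}

\section{A corona decomposition}\label{sec:corona}

\begin{definition}
A tree $S$ is \emph{$K$-charted} if there is a $1$-Lipschitz map $f\colon X\to\R^n$ such that
$$d(y,x_Q)\leq K|f(y)-f(x_Q)|\quad\text{whenever }Q\in S\text{ and }\ell(Q)/3\leq d(y,x_Q)\leq100\ell(S).$$
\end{definition}

\begin{theorem}\label{thm:corona}
There are $K$ and $\Lambda$, depending only on $n$ and $L$, with the following property. Let $R_0$ be a cube of generation at most $k$. The cubes $Q\subset R_0$ of generation at most $k$ can be partitioned into trees $S$, each of which is a single cube or is $K$-charted, so that
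$$\sum_S\ell(S)^n\lesssim\mathbf H:=\HH^n_\delta\big(B(x_{R_0},\Lambda\ell(R_0))\big),\qquad\delta=10^{-k}/\Lambda.$$
\end{theorem}

The proof occupies the rest of this section. The integer $M\geq M_0$ will be fixed in \S\ref{subsec:stop}, and $\Lambda=\Lambda(M)$ comes from Lemma \ref{lem:tame}.

\subsection{Stopping times}\label{subsec:stop}
We define weights $m(Q)$ from the bottom up. In generation $k$, put $m(Q)=\ell(Q)^n$. For a larger cube, let $s(Q)$ be the sum of the weights of its children. If $s(Q)>2\ell(Q)^n$, call $Q$ \emph{heavy} and put $m(Q)=\ell(Q)^n$. Otherwise put $m(Q)=s(Q)$.

By induction, $m(Q)$ is the sum of $\ell(P)^n$ over some partition of $Q$ into cubes. So Lemma \ref{lem:width} gives $\ell(Q)^n\lesssim m(Q)\leq2\ell(Q)^n$. Also, by telescoping and \eqref{eq:level},
$$\sum_{Q\text{ heavy}}\ell(Q)^n\leq\sum_Q\big(s(Q)-m(Q)\big)\leq\sum_{Q\in\DD_k,\ Q\subset R_0}\ell(Q)^n\lesssim\mathbf H.$$
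Call a cube \emph{marked} if it is heavy, is not $M$-tame, or has generation $k$. With Lemma \ref{lem:tame} we get
\begin{equation}\label{eq:marked}
\sum_{Q\text{ marked}}\ell(Q)^n\lesssim_M\mathbf H.
\end{equation}

Next we select \emph{roots}, starting with $R_0$. Let $0<\eta\leq c_2$ be a constant to be chosen. If a root is marked, it forms a tree by itself, and its children of generation at most $k$ become roots. If a root $R$ is not marked, let $f_R$ be the map given by Lemma \ref{lem:map}. Let $\Stop(R)$ consist of the maximal cubes $P\subset R$ that are marked or satisfy $|f_R(P)|<\eta\ell(P)^n$. These cubes partition $R$, and they become roots. Let $\TT(R)$ be the tree of cubes $Q\subset R$ that lie strictly above $\Stop(R)$.

No cube of $\TT(R)$ is heavy, so $m$ is additive there. Hence there is $C_3=C_3(n,L)\geq1$ such that
\begin{equation}\label{eq:light}
\sum_{P\in\mathcal F}\ell(P)^n\leq C_3\ell(Q)^n
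\end{equation}
whenever $Q\in\TT(R)$ and $\mathcal F\subset\TT(R)\cup\Stop(R)$ is a family of disjoint subcubes of $Q$.

Neither $c_2$ nor $C_3$ depends on $M$. We put $\eta=c_2/(2C_3)$, and then fix $M\geq M_0$ so that Proposition \ref{prop:chart} holds for this $\eta$.

By \eqref{eq:light}, the images under $f_R$ of the unmarked cubes of $\Stop(R)$ have total measure at most $\frac12c_2\ell(R)^n$. Since $|f_R(R)|\geq c_2\ell(R)^n$, we obtain
$$\ell(R)^n\lesssim\sum_{P\in\Stop(R)\text{ marked}}\ell(P)^n.$$
Each cube belongs to at most one family $\Stop(R)$. So \eqref{eq:marked} gives
\begin{equation}\label{eq:roots}
\sum_{R\text{ root}}\ell(R)^n\lesssim\mathbf H.
\end{equation}

\subsection{Packing estimates}
Fix an unmarked root $R$, and write $\TT=\TT(R)$ and $f=f_R$. Call $Q\in\TT$ an \emph{edge cube} if some cube $M$-near $Q$ is not in $\TT$. Call it an \emph{overlap cube} if it is not an edge cube and condition (ii) of Proposition \ref{prop:chart} fails.

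\begin{lemma}\label{lem:edge}
The edge cubes satisfy $\sum\ell(Q)^n\lesssim\ell(R)^n$.
\end{lemma}

\begin{proof}
For $E\subset X$, let $\mathcal A(E)=\{Q\in\TT:\dist(x_Q,E)\leq10^M\ell(Q)\}$. This family is closed under taking parents in $\TT$. We first show that if $Q_0\in\TT$ is disjoint from $E$, then
\begin{equation}\label{eq:porous}
\sum_{Q\in\mathcal A(E),\ Q\subset Q_0}\ell(Q)^n\lesssim\ell(Q_0)^n.
\end{equation}
For $Q$ in this sum we have $\dist(x_Q,E)\geq\ell(Q)/3$. So the cube containing $x_Q$ that lies $M+2$ generations below $Q$ is not in $\mathcal A(E)$. Let $Q^*$ be the largest subcube of $Q$ that contains $x_Q$ and is not in $\mathcal A(E)$. Its parent is in $\mathcal A(E)$. Therefore $Q^*\in\TT\cup\Stop(R)$, and distinct cubes $Q^*$ are disjoint. Each arises from at most $M+2$ cubes $Q$, all of comparable size. Now \eqref{eq:light} gives \eqref{eq:porous}.

The cubes with $\ell(Q)\geq10^{-M}\ell(R)$ contribute $\lesssim\ell(R)^n$, by \eqref{eq:light}. Every other edge cube either lies in $\mathcal A(X\setminus R)$, or lies in $\mathcal A(P)$ for some $P\in\Stop(R)$ with $\ell(Q)\leq10^M\ell(P)$. The first kind is handled by \eqref{eq:porous} with $Q_0=R$.

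For the second kind, fix $P$. By \eqref{eq:few}, the family $\mathcal A(P)$ has $\lesssim1$ cubes with $\ell(P)\leq\ell(Q)\leq10^M\ell(P)$. Each smaller cube of $\mathcal A(P)$ lies in one of those of size $\ell(P)$, and these are disjoint from $P$. By \eqref{eq:porous}, the total contribution of $P$ is $\lesssim\ell(P)^n$. We sum over $P$ using \eqref{eq:light}.
\end{proof}

The count in the next proof is the one used for well-separated pair decompositions \cite{CK}.

\begin{lemma}\label{lem:overlap}
The overlap cubes satisfy $\sum\ell(Q)^n\lesssim\ell(R)^n$.
\end{lemma}

\begin{proof}
Let $\mathcal P$ be the set of pairs $(P,P')$ of cubes of $\TT$ with
$$\ell(P)=\ell(P')\leq\dist(P,P')\leq2\cdot10^{2M}\ell(P).$$
Each overlap cube $Q$ has a pair in $\mathcal P$ that is $M$-near it and satisfies $\ell(Q)^n\lesssim|f(P)\cap f(P')|$. By \eqref{eq:few}, each pair serves $\lesssim1$ cubes $Q$.

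We claim that for any finite set $E\subset X$, there are $\lesssim\#E$ pairs in $\mathcal P$ whose two cubes both meet $E$. Choose increasing maximal $10^{-i}$-separated subsets $E^i\subset E$, $i\in\Z$. Given such a pair, of generation $i$, there are points of $E^{i+1}$ within $10^{-i-1}$ of $P$ and of $P'$. These two points are distinct, and their distance is less than $10^{2M+1-i}$. So one of them lies in $E^{i+1}\setminus E^{i-2M-1}$, and we charge the pair to that point. A point is charged in at most $2M+2$ generations, and $\lesssim1$ times in each by \eqref{eq:few}. This proves the claim.

For $w\in\R^n$, let $E_w$ contain one point of $f^{-1}(w)$ from each cube of $\Stop(R)$ that meets $f^{-1}(w)$. A cube $P\in\TT$ meets $E_w$ exactly when $w\in f(P)$. The claim and \eqref{eq:light} give
\[\sum_{(P,P')\in\mathcal P}|f(P)\cap f(P')|\lesssim\int_{\R^n}\#E_w\,dw=\sum_{P\in\Stop(R)}|f(P)|\lesssim\ell(R)^n.\qedhere\]
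\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:corona}]
The marked roots and the trees $\TT(R)$ partition the cubes under consideration. We subdivide each $\TT(R)$. Each edge cube and each overlap cube forms a tree by itself. We group the remaining cubes into maximal trees $S$.

The cube $R$ is an edge cube, since its parent is not in $\TT(R)$. So the top of each $S$ is a child of an edge cube or an overlap cube. By Lemmas \ref{lem:edge} and \ref{lem:overlap} and by \eqref{eq:light}, the trees inside $\TT(R)$ contribute $\lesssim\ell(R)^n$ in total. Now \eqref{eq:roots} gives the required bound.

Proposition \ref{prop:chart} applies to $f_R$ and to every cube of $S$. If $Q\in S$ and $\ell(Q)/3\leq d(y,x_Q)\leq100\ell(S)$, then some $Q'\in S$ with $Q\subset Q'$ has $\ell(Q')/100\leq d(y,x_Q)\leq100\ell(Q')$. Hence $S$ is $M$-charted.
\end{proof}

\section{Differentiation of Lipschitz maps}\label{sec:diff}

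Let $Y$ be a Banach space and $g\colon\R^n\to Y$. For a ball $B=B(u,r)$, set
\begin{align*}
\md_g(u,r)&=\frac1r\inf_N\sup_{x,y\in B}\big|\|g(x)-g(y)\|-N(x-y)\big|,\\
\aff_g(u,r)&=\frac1r\inf_T\sup_{x\in B}\|g(x)-T(x)\|,
\end{align*}
where $N$ runs over seminorms and $T$ over affine maps. Azzam and Schul \cite{AS14} proved a Carleson condition for the balls with $\md_g>\e$, for each fixed $\e$. We need the following summed form.

\begin{proposition}\label{prop:diff}
Let $g\colon\R^n\to Y$ be $1$-Lipschitz and supported in $B(0,1)$.
\begin{enumerate}[(a)]
\item If $p>2n+2$, then $\sum_{i\geq0}\int_{\R^n}\md_g(u,2^{-i})^p\,du\lesssim1$.
\item If $Y$ and $p$ are as in Theorem \ref{thm:banach}, then $\sum_{i\geq0}\int_{\R^n}\aff_g(u,2^{-i})^p\,du\lesssim1$.
\end{enumerate}
\end{proposition}

Write $\rho(x,h)=\|g(x+h)-g(x)\|$, and define
\begin{align*}
\tau(u,r)&=r^{-1}\sup|\rho(x,h)-\rho(x',h)|,\\
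\kappa(u,r)&=r^{-1}\sup\big(\rho(x,h/2)+\rho(x+h/2,h/2)-\rho(x,h)\big).
\end{align*}
The suprema are over $x,x'\in B(u,4r)$ and $|h|\leq8r$. Both quantities are at most $8$.

\begin{lemma}\label{lem:seminorm}
We have $\md_g(u,r)\lesssim\tau(u,r)+\kappa(u,r)$.
\end{lemma}

\begin{proof}
Put $\e=(\tau+\kappa)r$ and $F(h)=\rho(u,h)$. For $|h|,|h'|\leq4r$,
$$F(h+h')\leq F(h)+F(h')+\e,\qquad|F(2h)-2F(h)|\leq\e,\qquad|F(-h)-F(h)|\leq\e.$$
Thus $F(\frac{h+h'}2)\leq\frac12(F(h)+F(h'))+\e$. On a segment in $B(0,4r)$, let $m$ be the maximum of $F$ minus its affine interpolant. Apply the last inequality at a maximum point, taking $h$ to be the nearer endpoint. This gives $m\leq m/2+\e$. By Carath\'eodory's theorem, the convex envelope $F_1$ of $F$ on $B(0,4r)$ satisfies $0\leq F-F_1\leq2n\e$.

For $|h|\leq2r$, let $\xi_h$ be a subgradient of $F_1$ at $h$. The subgradient inequality at the points $0$ and $2h$ gives $|\xi_h\cdot h-F(h)|\lesssim\e$. At the points $\pm h'$ it then gives $|\xi_h\cdot h'|\leq F(h')+C\e$ for all $|h'|\leq4r$. So the seminorm $N(v)=\sup_h|\xi_h\cdot v|$ is within $C\e$ of $F$ on $B(0,2r)$. Since $|\rho(x,h)-F(h)|\leq\e$ for $x\in B(u,r)$, the lemma follows.
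\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:diff}]
(a) Put $t_i=2^{-i}$. By Lemma \ref{lem:seminorm}, it is enough to prove that for $0<\delta<1$,
\begin{equation}\label{eq:weak}
\sum_i|\{u:\kappa(u,t_i)>\delta\}|\lesssim\delta^{-2n-1},\qquad\sum_i|\{u:\tau(u,t_i)>\delta\}|\lesssim\delta^{-2n-2}\log\tfrac2\delta.
\end{equation}
For $|v|\leq9$, let $a_i(x,v)=\rho(x,t_iv)/t_i$. This function is at most $9$ and vanishes for $|x|>10$. It is $(2/t_i)$-Lipschitz in $x$ and $1$-Lipschitz in $v$. By the triangle inequality,
$$b_i(x,v):=\tfrac12\big(a_{i+1}(x,v)+a_{i+1}(x+t_{i+1}v,v)\big)-a_i(x,v)\geq0.$$
Telescoping gives $\sum_i\int b_i\,dx\lesssim1$. If $\kappa(u,t_i)>\delta$, then $b_i>\delta/2$ on a subset of $B(u,5t_i)\times B(0,9)$ of measure $\gtrsim\delta^{2n}t_i^n$. Integrating in $u$ and summing over $i$ gives the first bound in \eqref{eq:weak}.

For the second bound, let $G_t$ be the Gaussian with Fourier transform $e^{-t^2|\xi|^2}$. Convolutions and $L^2$ norms are taken in $x$. Choose an integer $J\geq1$ with $J\lesssim\log(2/\delta)$ such that $\tilde a_i=G_{t_{i+J}}*a_i$ is within $\delta/20$ of $a_i$. Put $E_i(v)=\|G_{t_i}*a_i\|_2^2\lesssim1$.

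Since all the $b_j$ are nonnegative, $a_i$ is at most an average of translates of $a_{i+J}$. Hence $\|\tilde a_i\|_2^2\leq E_{i+J}$. For $|z|\leq10t_i$ we have
$$|e^{\mathrm iz\cdot\xi}-1|^2\lesssim1-e^{-2(t_i^2-t_{i+J}^2)|\xi|^2}.$$
So Plancherel's theorem gives
\begin{equation}\label{eq:planch}
\|\tilde a_i(\cdot+z,v)-\tilde a_i(\cdot,v)\|_2^2\lesssim\|\tilde a_i\|_2^2-E_i\leq E_{i+J}-E_i.
\end{equation}
The sum of the right side over $i$ is $\lesssim J$.

Suppose that $\tau(u,t_i)>\delta$. Then there are $x\in B(u,4t_i)$ and $|v|\leq8$ such that $|a_i(x,v)-a_i(y,v)|>\delta/2$ for at least half of the points $y\in B(u,t_i)$. For these $y$, the bound $|\tilde a_i(x,v)-\tilde a_i(y,v)|>\delta/5$ holds even after $x$ is moved by up to $\delta t_i/20$ and $v$ by up to $\delta/20$. Therefore
$$\int_{|v|\leq9}\int_{|z|\leq10t_i}\int_{B(u,t_i)}|\tilde a_i(y+z,v)-\tilde a_i(y,v)|^2\,dy\,dz\,dv\gtrsim\delta^{2n+2}t_i^{2n}.$$
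Integrating in $u$, applying \eqref{eq:planch}, and summing over $i$ gives the second bound.

(b) Let $\omega(u,r)$ be the infimum, over affine $T$, of the $L^p$ average of $r^{-1}\|g-T\|$ on $B(u,r)$. The modulus of convexity of $Y$ also has power type $p$. For such spaces, Hyt\"onen and Naor \cite{HN} proved that $\int_{\R^n}\int_0^\infty\omega(u,r)^p\,\frac{dr}r\,du\lesssim1$ for every $g$ as in the statement. Hence $\sum_{i\in\Z}\|\omega(\cdot,2^{-i})\|_p^p\lesssim1$.

For $x\in B(u,r)$, compare nearly optimal affine maps on $B(u,r)$ and on the successive balls $B(x,2^{1-m}r)$. The supremum of an affine map on a ball is comparable to its $L^p$ average, so
$$\aff_g(u,r)\lesssim\sum_{m\geq0}2^{-m}\sup_{x\in B(u,r)}\omega(x,2^{1-m}r).$$
For such $x$ and for $t\leq2r$, we have $\omega(x,t)^p\lesssim t^{-n}\int_{B(u,3r)}\omega(y,2t)^p\,dy$. Thus
$$\|\aff_g(\cdot,r)\|_p\lesssim\sum_{m\geq0}2^{-m(1-n/p)}\|\omega(\cdot,2^{2-m}r)\|_p.$$
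Since $p>n$, Minkowski's inequality finishes the proof.
\end{proof}

\section{Flatness estimates and dimension}\label{sec:proofs}

We treat the metric and Banach cases together. In the metric case, we embed $X$ isometrically in $Y=\ell^\infty(X)$, let $\theta=\theta_X$, and take $p>2n+2$. In the Banach case, $\theta=\theta_X^Y$ and $p$ is as in Theorem \ref{thm:banach}. In both cases $\theta\leq1$. Set
$$\theta(Q)=\sup\{\theta(x,r):x\in Q,\ \ell(Q)/10\leq r\leq\ell(Q)\}.$$

\begin{theorem}\label{thm:local}
With the notation of Theorem \ref{thm:corona}, the cubes $Q\subset R_0$ of generation at most $k$ satisfy $\sum\theta(Q)^p\ell(Q)^n\lesssim\mathbf H$.
\end{theorem}

\begin{proof}
By Theorem \ref{thm:corona}, it is enough to prove that $\sum_{Q\in S}\theta(Q)^p\ell(Q)^n\lesssim\ell(S)^n$ for a $K$-charted tree $S$. Let $f$ be its map and let $x_0$ be the center of its top. We may assume that $f(x_0)=0$. Put $w_Q=f(x_Q)$. The points $w_Q$ that come from cubes of $S$ of a given size $\ell$ are $\ell/(3K)$-separated. Also,
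\begin{equation}\label{eq:chart}
d(y,x_Q)\leq K|f(y)-w_Q|+\ell(Q)\qquad\text{for }Q\in S,\ y\in B(x_0,50\ell(S)).
\end{equation}

\emph{Step 1: an approximate inverse of $f$.} Consider the $1$-Lipschitz function
$$D(w)=\min_{Q\in S}\big(|w-w_Q|+\ell(Q)\big).$$
Going from small cubes to large ones, select greedily a family $S_0\subset S$ for which the balls $B(w_Q,\ell(Q))$ are disjoint. For each $w\in\R^n$ there is then $Q\in S_0$ with $|w-w_Q|+\ell(Q)\leq3D(w)$. Put $y_w=x_Q$.

By \eqref{eq:chart}, the map $w_Q\mapsto x_Q$, $Q\in S_0$, is $(K+1)$-Lipschitz. A Lipschitz map from a subset of $\R^n$ to a Banach space extends to $\R^n$, with its constant multiplied by at most $C(n)$ \cite{JLS}. Let $g\colon\R^n\to Y$ be such an extension. Using \eqref{eq:chart} again, we have
\begin{equation}\label{eq:inverse}
|f(y_w)-w|+\|g(w)-y_w\|\lesssim D(w),\qquad\|g(f(y))-y\|\lesssim D(f(y))
\end{equation}
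for all $w\in\R^n$ and $y\in B(x_0,50\ell(S))$.

\emph{Step 2: a pointwise bound.} For $Q\in S$, write $\ell=\ell(Q)$ and $B_Q=B(w_Q,20\ell)$. Let $e(Q)=\ell^{-1}\sup_{B_Q}D\leq21$. Let $\gamma(Q)$ be $\md_g(w_Q,20\ell)$ in the metric case and $\aff_g(w_Q,20\ell)$ in the Banach case. We claim that
\begin{equation}\label{eq:pointwise}
\theta(Q)\lesssim\e:=e(Q)+\gamma(Q).
\end{equation}
We may assume that $\e$ is small. Let $N$ be a nearly optimal seminorm on $B_Q$. In the Banach case, take $N(v)=\|T(v)-T(0)\|$ for a nearly optimal affine map $T$. Since $f$ is $1$-Lipschitz, \eqref{eq:inverse} gives
$$|w-w'|\leq d(y_w,y_{w'})+C\e\ell\leq N(w-w')+C'\e\ell\qquad\text{for }w,w'\in B_Q.$$
Hence $\frac12|v|\leq N(v)\lesssim|v|$, and $N$ is a norm.

Let $x\in Q$ and $\ell/10\leq r\leq\ell$. By \eqref{eq:inverse}, the map $f\colon B(x,r)\to(\R^n,N)$ changes distances by $\lesssim\e\ell$. If $N(w-f(x))\leq r-C\e\ell$ with $C$ large, then $w\in B_Q$, the point $y_w$ lies in $B(x,r)$, and $N(f(y_w)-w)\lesssim\e\ell$. So $f(B(x,r))$ is within Hausdorff distance $\lesssim\e\ell$ of the $N$-ball of radius $r$ around $f(x)$. This gives $\theta_X(x,r)\lesssim\e$.

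In the Banach case, $V=T(\R^n)$ is an $n$-plane. Each $y\in X\cap B(x,r)$ is within $C\e\ell$ of $T(f(y))$. If $T(w)\in B(x,r)$, then $N(w-f(x))\leq r+C\e\ell$. So $w\in B_Q$, and $T(w)$ is within $C\e\ell$ of $y_w$. This proves \eqref{eq:pointwise}.

\emph{Step 3: summation.} There is a ball of radius $e(Q)\ell(Q)/2$ inside $2B_Q$ on which $D\simeq e(Q)\ell(Q)$. Therefore
$$e(Q)^p\ell(Q)^n\lesssim\int_{2B_Q}\big(D(u)/\ell(Q)\big)^{p-n}\,du.$$
A point $u$ lies in $2B_Q$ for $\lesssim1$ cubes of each generation, and only if $\ell(Q)\geq D(u)/41$ and $|u|\leq42\ell(S)$. Since $p>n$, summing a geometric series gives $\sum_{Q\in S}e(Q)^p\ell(Q)^n\lesssim\ell(S)^n$.

Finally, multiply $g-g(0)$ by a Lipschitz cutoff that equals $1$ on $B(0,100\ell(S))$ and vanishes outside $B(0,200\ell(S))$. The result has Lipschitz constant $\lesssim1$ and the same numbers $\gamma(Q)$. If $|u-w_Q|<\ell(Q)/(6K)$ and $21\ell(Q)\leq t\leq42\ell(Q)$, then $\gamma(Q)$ is at most a constant times the corresponding number of $B(u,t)$. These sets of points $u$ are disjoint within each generation. Proposition \ref{prop:diff}, after rescaling, now gives $\sum_{Q\in S}\gamma(Q)^p\ell(Q)^n\lesssim\ell(S)^n$.
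\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:banach} and of the first inequality in Theorem \ref{thm:main}]
Taking $R_0=X$ and letting $k\to\infty$ in Theorem \ref{thm:local}, we get $\sum_Q\theta(Q)^p\ell(Q)^n\lesssim\HH^n(X)$.

Assign to $x\in N_k$ the cube $Q\ni x$ with $\ell(Q)/10<r_k\leq\ell(Q)$. Each generation is used for at most four values of $k$. Fix $J$ with $10^J>30A$, and let $P\ni x$ be the cube $J$ generations below $Q$. Distinct points of $N_k$ give distinct cubes $P$. The points for which $P$ is $10^{J+1}$-crowded contribute $\lesssim\HH^n(X)$, by Lemma \ref{lem:crowded}. If $P$ is not so crowded, then $Q$ contains $\lesssim1$ points of $N_k$. So the other points contribute $\lesssim\sum_Q\theta(Q)^p\ell(Q)^n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:wiggly}]
Let $x\in X$ and $r<\min\{r_0,1\}$. Let $R_0\ni x$ be the largest cube with $(\Lambda+2)\ell(R_0)\leq r/2$. We apply Theorem \ref{thm:local} to $m$ generations below $R_0$. By Lemma \ref{lem:width}, each of them contributes $\gtrsim\e^pr^n$. So there is a constant $C\geq10$ such that
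$$m\e^pr^n\lesssim\HH^n_{6\lambda r}(B(x,r/2)),\qquad\lambda=10^{-m}/C.$$
It follows that a maximal $3\lambda r$-separated subset of $B(x,r/2)$ has $\gtrsim m\e^p\lambda^{-n}$ points.

Choose $m\simeq\e^{-p}$ so that this number is at least $2\lambda^{-n}$. Then every small ball of radius $r$ contains at least $2\lambda^{-n}$ balls of radius $\lambda r$ at mutual distance at least $\lambda r$. Iterating this and applying the mass distribution principle, we get
\[\dim_HX\geq\frac{\log(2\lambda^{-n})}{\log(1/\lambda)}\geq n+c\,\e^p.\qedhere\]
\end{proof}

\section{The upper bound on measure}\label{sec:converse}

Here we prove the second inequality in Theorem \ref{thm:main}, for any compact metric space $X$ of diameter $1$. The comparison of measures below is a quantitative form of Christensen's argument for uniformly distributed measures \cite{Chr}.

\begin{proof}[Proof of the second inequality in Theorem \ref{thm:main}]
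Put $t_k=r_k/A$. Comparing diameters shows that $\theta_X(x,1)\geq1/2$, so $J_{1/2}(X)\gtrsim1$. For $x\in N_k$ let $\theta_k(x)=\theta_X(x,r_k)+\sigma_k$. We take the numbers $\sigma_k>0$ so small that
$$I_k:=\sum_{x\in N_k}\theta_k(x)^{1/2}t_k^n\quad\text{satisfies}\quad\sum_kI_k\lesssim J_{1/2}(X).$$
Call $(k,x)$ \emph{flat} if $\theta_k(x)\leq\e_0$, where $\e_0=\e_0(n,A)$ is small.

If $(k,x)$ is flat, there is a Borel map from a normed ball of radius $r_k$ to $B(x,r_k)$ that is isometric and onto up to errors $\lesssim\theta_k(x)r_k$. A point $z$ of the normed ball is at distance $r_k+\|z\|$ from some other point of it. So $x$ corresponds to the center, up to the same error. Normalize Lebesgue measure so that the unit ball of the norm has mass $1$, and let $\nu_{k,x}$ be its push-forward. Then
\begin{equation}\label{eq:uniform}
\big|\nu_{k,x}(B(y,s))^{1/n}-s\big|\lesssim\theta_k(x)t_k\qquad\text{for }y\in B(x,40t_k),\ s\leq20t_k.
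\end{equation}
Moreover, a $t_k$-separated set has $\lesssim1$ points in $B(x,40t_k)$.

For any $x\in N_k$, consider the flat pairs $(k',x')$ with $k'\in\{k,k+1\}$ and $d(x,x')\leq3t_k$. Let $\mu_{k,x}=\nu_{k',x'}$ for such a pair with $\theta_{k'}(x')$ smallest, and let $\mu_{k,x}=0$ if there is none. Let $\{\phi_{k,x}\}_{x\in N_k}$ be the partition of unity obtained by normalizing the functions $(2t_k-d(x,\cdot))_+$. Put
$$v_k(x)=\int\phi_{k,x}\,d\mu_{k,x},\qquad V_k=\sum_{x\in N_k}v_k(x).$$
We always have $v_k(x)\lesssim t_k^n$, and $v_k(x)\gtrsim t_k^n$ if $(k,x)$ is flat. Hence
\begin{equation}\label{eq:V}
V_0\lesssim I_0,\qquad\#N_k\,t_k^n\lesssim V_k+I_k.
\end{equation}

We claim that $V_{k+1}\leq V_k+CI_{k+1}$. The pairs $(k+1,x')$ that are not flat contribute $\lesssim I_{k+1}$ to $V_{k+1}$. Let $(k+1,x')$ be flat, and put $\theta=\theta_{k+1}(x')$. The product $\phi=\phi_{k+1,x'}\phi_{k,x}$ is nonzero for $\lesssim1$ points $x\in N_k$, all within $3t_k$ of $x'$. It is $(C/t_k)$-Lipschitz and supported in $B(x',t_k)$. Both $\mu'=\mu_{k+1,x'}$ and $\mu=\mu_{k,x}$ satisfy \eqref{eq:uniform} with error $\lesssim\theta t_k$, for $y\in B(x',5t_k)$ and $s\leq5t_k$. Take $s=\theta^{1/2}t_k$. Then consecutive terms in the list
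$$\int\phi\,d\mu',\quad s^{-n}\!\!\iint\limits_{d(y,z)\leq s}\!\!\phi(y)\,d\mu'(y)\,d\mu(z),\quad s^{-n}\!\!\iint\limits_{d(y,z)\leq s}\!\!\phi(z)\,d\mu'(y)\,d\mu(z),\quad\int\phi\,d\mu$$
differ by $\lesssim\theta^{1/2}t_k^n$. Summing over $x$ and $x'$ proves the claim.

By the claim and \eqref{eq:V}, we have $\#N_k\,t_k^n\lesssim J_{1/2}(X)$ for all $k$. The balls $B(x,t_k)$, $x\in N_k$, cover $X$. Letting $k\to\infty$ gives $\HH^n(X)\lesssim J_{1/2}(X)$.
\end{proof}

\end{document}
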